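# Embedding into ℓ₁³ is polynomial; embedding into ℓ₁⁴ is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every fixed $k$, the complexity of deciding whether a finite metric space embeds isometrically in $\ell_1^k$. The problem is polynomial for $k=3$ and strongly NP-complete for $k\ge4$. We also show that for no $k\ge3$ is embeddability characterized by subspaces of bounded size. This answers a question of Malitz and Malitz from 1992.

## 1. Introduction

All embeddings are isometric, and the input is a full rational distance matrix on $n$ points.

**Previous results.** Embeddability in $\ell_1^2$ can be decided in time $O(n^2)$, by Eppstein [9] and by Catusse, Chepoi and Vaxès [6], improving on Edmonds [8]. Embeddability in $\ell_1$ of unrestricted dimension is NP-complete [1], as is embeddability in $\ell_\infty^3$ [8]. The case of $\ell_1^3$ is recorded as open in [6]. To my knowledge, the complexity was not known for any fixed $k\ge3$.

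Let $c(k)$ be the least number such that a finite metric space embeds in $\ell_1^k$ whenever all its subspaces with at most $c(k)$ points do. Malitz and Malitz [11] proved $c(2)\le11$ and asked whether $c(k)$ is finite for $k\ge3$. Bandelt and Chepoi [2] proved $c(2)=6$. For $k\ge3$ only finite lower bounds were known [2, 3], and finiteness still appears as an unproved hypothesis in [5]. The analogue for $\ell_\infty^3$ is false [8].

**New results.**

**Theorem 1.** One can decide in polynomial time whether a finite metric space embeds in $\ell_1^3$, and find an embedding if one exists.

**Theorem 2.** For every fixed $k\ge4$, embeddability in $\ell_1^k$ is NP-complete, even for integer distances of size $O(n)$. Under the Exponential Time Hypothesis it cannot be decided in time $2^{o(n)}$.

**Theorem 3.** For every $N\ge4$ there is a metric space on $3N+2$ points that embeds in no $\ell_1^k$, although every subspace with fewer than $N$ points embeds in $\mathbb Z^3\subset\ell_1^3$. Hence $c(k)=\infty$ for all $k\ge3$.

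The exponent in Theorem 1 is very large, and I have not tried to optimize it.

**Approach.** Eppstein [9] builds the planar tight span one point at a time, computing distances from a bounded number of representative sites. He then embeds it as a path of rigid blocks joined at hinges. We carry this scheme to dimension three. Since $\ell_1^3$ is not hyperconvex, we use weighted cuts in place of the tight span. The use of heights along a diagonal comes from [8].

The new phenomenon is that a block can flex, and the flex can pass from block to block over arbitrarily long distances. This gives Theorem 3. Theorem 1 holds because the transmission cannot branch (Lemma 14).

## 2. Cuts

Let $f:Y\to\mathbb R^k$ with $Y$ finite. The *weight* of a cut $S|S'$ of $Y$ is the $\ell_1$-distance between the bounding boxes of $f(S)$ and $f(S')$. These weights form the *cut measure* of $f$. Its *support* consists of the cuts of positive weight, of which there are at most $k|Y|$. We use three standard facts (see [7]).

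**(C1)** $\|f(p)-f(q)\|_1$ is the total weight of the cuts separating $p$ and $q$. So if $q$ is metrically between $p$ and $r$, no cut of the support separates $q$ from both.

**(C2)** Suppose each cut of the support splits one of $k$ given linear orders into two intervals. Assigning each weight to such an order gives a map with the same cut measure whose coordinates are weakly increasing in the given orders.

**(C3)** Two maps into $\ell_1^2$ that induce the same distances have the same cut measure.

Fact (C3) follows from a theorem of Bandelt and Dress [4]: a distance function has at most one representation as a positive combination of cuts in which no four points are split in all three two-against-two ways. One axis splits four points in at most one such way.

## 3. Proof of Theorem 3

Write $\mathbf 1=(1,1,1)$. For $t\in\{1,2\}$ and $1\le j\le N$, let $T_j(t)$ be the triple
$$2j\mathbf 1+(0,t,3),\qquad 2j\mathbf 1+(3,0,t),\qquad 2j\mathbf 1+(t,3,0).$$
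The distances do not depend on $t$. They equal $6$ within a triple. Between $T_j$ and $T_l$ with $j<l$ they equal $6(l-j)$, except that three pairs have distance $8$ when $l=j+1$. Add points $a,b$ with
$$d(a,p)=6j-2,\qquad d(b,p)=6(N-j)+4\quad(p\in T_j),\qquad d(a,b)=6N+2.$$

Delete any one triple $T_j$. Map $a$ to $2\cdot\mathbf 1$ and $T_l$ to $T_l(1)$ for $l<j$. Map $T_l$ to $T_l(2)-(1,0,0)$ for $l>j$, and $b$ to $(2N+3)\mathbf 1-(1,0,0)$. Coordinatewise, $a$ is least, $b$ is greatest, and everything before the deleted triple lies below everything after it. The coordinate sum on $T_l$ is $6l+4$. So this map is an embedding. Thus all subspaces with fewer than $N$ points embed in $\mathbb Z^3$, and in particular $d$ is a metric.

Suppose the whole space embeds in some $\ell_1^k$. Every point is between $a$ and $b$, so every cut of the support separates $a$ from $b$. The total weight is therefore $6N+2$.

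The cuts splitting a given triple have weight $9$, half its perimeter. A cut splitting both $T_j$ and $T_l$, with $j<l$, puts some $p\in T_j$ with $b$ and some $q\in T_l$ with $a$. For given $p,q$, such cuts have total weight $\frac12(d(p,q)+d(a,p)-d(a,q))$. This is $1$ for the $3(N-1)$ exceptional pairs and $0$ otherwise. So the total weight is at least $9N-3(N-1)=6N+3$, a contradiction. ∎

## 4. Proof of Theorem 2

For membership in NP, guess the order of the points on each axis and solve a linear program.

It suffices to prove hardness for $k=4$. Give $X\times\{0,1\}$ the sum metric. By (C1), any support cut separating some $(p,0)$ from $(p,1)$ is the cut between the two layers. This cut crosses all other support cuts, so it occupies an axis alone. Hence $X\times\{0,1\}$ embeds in $\ell_1^{k+1}$ if and only if $X$ embeds in $\ell_1^k$.

**The formula.** Start with a 3-CNF formula. Replace each all-positive clause $(x\vee y\vee z)$ by $(x\vee y\vee\neg w)\wedge(w\vee z)$ with $w$ new, and treat all-negative clauses dually. Give each occurrence of a variable its own copy, using at least two copies per variable, and join the copies by a cycle of implications.

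Let $G^+$ and $G^-$ be the variable–clause incidence graphs of positive and negative occurrences. Both have maximum degree at most two. In both, every variable is adjacent to an implication clause of degree one. So both are disjoint unions of paths.

Let $N$ be the total number of variables and clauses. Number them by $i=1,\dots,N$ so that neighbours in $G^+$ are consecutive. Number them also by $j=1,\dots,N$ so that neighbours in $G^-$ are consecutive.

**The metric.** Put $H=8N+2$. Every point has a label $(a,b)$. Unless stated otherwise, the distance between two points is their label distance $|\Delta a|+|\Delta b|$. The points are:

- the four corners of $[0,H]^2$;
- two *twins* labelled $(H-1,0)$ at distance $2$, and two twins labelled $(0,H-1)$ at distance $2$;
- a *stopper* $(8i,0)$ for each $1\le i\le N$, unless objects $i$ and $i+1$ are adjacent in $G^+$, and likewise stoppers $(0,8j)$ for $G^-$;
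- for each variable or clause, a four-point *gadget* with centre $(8i-4,8j-4)$.

A variable gadget has all four labels at its centre. Its distances are those of the corners of a $6\times8$ rectangle in $\ell_1^2$.

A clause gadget has points $p,p',q,q'$ with label offsets $(-1,-1)$, $(1,1)$, $(-1,1)$, $(1,-1)$. We set $d(p,p')=d(q,q')=4$ and the other four distances to $13$.

This is a metric. Distances exceed label distances only within a gadget or twin pair, and each of these is itself a metric space. For a pair whose distance exceeds its label distance, a detour through an outside point has length at least $14$ in the case of a gadget, and at least $2$ in the case of twins.

**An embedding gives a satisfying assignment.** Every point is between both pairs of opposite corners. By (C1), every support cut splits the corners as left against right, or as bottom against top. These two types cross, so each axis carries only one type.

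After reflections and a translation, all coordinates are nonnegative, those of the first type sum to $a$, and those of the second type sum to $b$. The twins force at least two axes of each type. So we may write $a=x_1+x_2$ and $b=x_3+x_4$. With $u=x_1-x_2$ and $v=x_3-x_4$,
$$d=d_1+d_2,\qquad d_1=\max(|\Delta a|,|\Delta u|),\qquad d_2=\max(|\Delta b|,|\Delta v|).$$

Define the *span* of a set in the first plane as
$$[\min x_1+\min x_2,\ \max x_1+\max x_2]=\Big[\min_{r,s}\tfrac{a_r+a_s-|u_r-u_s|}2,\ \max_{r,s}\tfrac{a_r+a_s+|u_r-u_s|}2\Big].$$
A gadget point and a point outside that gadget have $d_1=|\Delta a|$, so they are coordinatewise comparable in this plane. Hence the spans of gadgets have disjoint interiors, and these interiors avoid the $a$-values of stoppers and corners. The same holds in the second plane. Call the distances from a gadget's centre to the ends of its two spans its four *reaches*.

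By (C3), the $(u,v)$-image of a variable gadget has widths $6$ and $8$. So its reaches are $3,3$ in one plane and $4,4$ in the other. Declare the variable true if its reaches in the first plane are $3$.

In a clause gadget, $|\Delta u|,|\Delta v|\le2$ on the pairs $pp'$ and $qq'$. One of $d_1(p,q)$ and $d_2(p,q)$ is at least $6.5$. In that plane, the four differences of $u$ (or $v$) between $\{p,p'\}$ and $\{q,q'\}$ have the same sign and exceed $2$ in absolute value. Therefore
$$d_\nu(p,q)+d_\nu(p',q')=d_\nu(p,q')+d_\nu(p',q)$$
for that plane $\nu$. Since $d_1+d_2=13$ on all four pairs, the identity holds in both planes. The reaches thus sum to at least
$$4+\tfrac12\big(d_1(p,q)+d_1(p',q')+d_2(p,q')+d_2(p',q)\big)=17.$$
So some reach exceeds $4$. There is no stopper or corner on that side. The neighbouring gadget is therefore a variable of the clause with reach $3$, and this variable satisfies the clause.

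**A satisfying assignment gives an embedding.** Orient each variable rectangle according to its truth value. For a clause, the values
$$(u,v)=(0,0),\ (1,-1),\ (8,5),\ (7,6)\quad\text{for }p,p',q,q'$$
give the correct distances and reaches $5,4,4,4$. Using the symmetries of the square of labels, point the reach $5$ towards a satisfying variable.

In the first plane, give the first twin pair $|\Delta u|=2$, and give all other non-gadget points with equal $a$ a common position. The spans of these pieces and of the gadgets do not overlap. So we can translate the pieces in the $u$-direction until their bounding boxes form an increasing chain. Do the same in the second plane. All distances are then correct.

The number of points and the distances are linear in the length of the formula. The ETH bound follows from the sparsification lemma [10]. ∎

## 5. Representative sites

The rest of the paper proves Theorem 1. The axes are $x,y,z$, and coordinates are written as superscripts.

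A point $u\in\mathbb R^3$ is a *hinge* of a set if the set lies in the union of two opposite open octants with apex $u$. An embedding $f$ of $Y$ is *tame* if, for some nonempty $K\subseteq Y$ with $|K|\le6$, no point of $f(Y)$ is a hinge of $f(K)$. The *sign table* of $f$ relative to $K$ records the signs of $f(p)^i-f(s)^i$ for all $p\in Y$, $s\in K$ and axes $i$.

**Proposition 4.** From a finite metric space $Y$ one can compute in polynomial time:

(a) for each nonempty $K\subseteq Y$ with $|K|\le6$, a list containing the sign table of every embedding in $\ell_1^3$;

(b) a list of cut families containing the support of every tame embedding.

The lists may contain spurious entries.

A *sketch* consists of sets $K\subseteq Z\subseteq Y$, with $1\le|K|\le6$ and $|Z|\le6\cdot13^3$, and a map $\theta:Z\to\mathbb R^3$. The axis-parallel planes through $\theta(K)$ divide space into at most $13^3$ relatively open *cells* of dimensions $0$ to $3$. A cell $\Gamma$ is *occupied* if it meets $\theta(Z)$. In that case, let $B_\Gamma\subseteq\Gamma$ be the bounding box of $\theta(Z)\cap\Gamma$.

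An embedding of a set containing $Z$ *fits* the sketch if it extends $\theta$ and maps into $\bigcup B_\Gamma$. For any $K$, every embedding of $Y$ fits a sketch: take the coordinate-extreme points of each cell. Call a sketch *tame* if no occupied cell consists of hinges of $\theta(K)$. Every tame embedding fits a tame sketch.

**Lemma 5.** Two embeddings fitting the same sketch put each common point in the same cell.

*Proof.* Let $u\in B_\Gamma$ and $v\in B_{\Gamma'}$ with $\Gamma\ne\Gamma'$. We show that $\phi(s)=\|s-u\|_1-\|s-v\|_1$ cannot vanish on $\theta(Z)$. Write $\phi=\phi_x+\phi_y+\phi_z$ by coordinates.

By symmetry, assume $B_\Gamma$ lies strictly below $B_{\Gamma'}$ in $x$, and $v^y-u^y\ge|v^z-u^z|$. Choose $s\in\theta(Z)\cap\Gamma$ with $s^y\le u^y$, and $s'\in\theta(Z)\cap\Gamma'$ with $s'^y\ge v^y$. Then
$$\phi(s)\le\phi_x(s)<\phi_x(s')\le\phi(s').$$
The middle inequality holds because $\phi_x$ is nondecreasing and strictly increases across the gap between the boxes. ∎

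**Lemma 6.** Two embeddings $f,g$ of the same set that fit the same tame sketch have the same cut measure.

*Proof.* For an occupied cell, consider the directions parallel to it along which all distances to $\theta(K)$ are constant in the cell. They form a space that is zero or is spanned by a vector with two entries $\pm1$ and one entry $0$. For a three-dimensional cell, this holds because two of the distance functions have nonparallel gradients in $\{\pm1\}^3$. For a smaller cell, one distance function suffices.

Suppose $f(p)\ne g(p)$. By Lemma 5 and symmetry, both lie in a cell $I\times J\times L$, with $I,J$ open intervals, and they differ by a multiple of $(1,-1,0)$. This direction preserves distances to $\theta(K)$ throughout the column $I\times J\times\mathbb R$. So $f-g$ is parallel to $(1,-1,0)$ at every point mapped into the column. Let $f'$ equal $g$ on those points and $f$ elsewhere.

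We check that $f'$ is an embedding. Let $r$ be mapped into the column, let $\Gamma$ be an occupied cell outside it, and put $\phi(s)=\|s-f(r)\|_1-\|s-g(r)\|_1$. Then $\phi_z=0$, and one of $\phi_x,\phi_y$ is constant on $\Gamma$. So on $\Gamma$, $\phi$ is a monotone function of one coordinate. It vanishes on $\theta(Z)\cap\Gamma$, hence on $B_\Gamma$, as required.

The maps $f$ and $f'$ have the same $z$-coordinate, so their $xy$-projections induce the same distances. By (C3) they have the same cut measure. Also $f'$ fits the sketch and differs from $g$ at fewer points. Induct. ∎

*Proof of Proposition 4.* Enumerate $K$ and $Z$. For given $\theta$, consider two kinds of test.

1. Does some fitting embedding of $Z\cup\{p\}$ give $p$ a specified row of the sign table?
2. For nonempty $U,U'$ of size at most six, does some fitting embedding of $Z\cup U\cup U'$ give $U$ and $U'$ disjoint bounding boxes?

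Each test is an existential formula of bounded size in linear inequalities. After Fourier–Motzkin elimination, all answers are determined by the position of $\theta$ in an arrangement of polynomially many hyperplanes in the fixed-dimensional space $\mathbb R^{3|Z|}$. We enumerate its faces, and so all answer vectors, in polynomial time.

Suppose an embedding $f$ of $Y$ fits $\theta$. By Lemma 5, the first tests give its sign table.

Two subsets have disjoint bounding boxes exactly when some support cut separates them. So if the sketch is tame, Lemma 6 shows that the second tests give the answers that hold for $f$. A bounding box is determined by six points, so these answers decide whether any given cut of any subset has positive weight. Now insert the points one at a time, testing both extensions of each current support cut and the new singleton cut. This computes the support of $f$. Abandon any answer vector that produces more than $3|Y|$ cuts. ∎

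**Finding tame embeddings.** For each family in list (b), look for three linear orders as in (C2). Fix a base point and represent each cut by its side avoiding that point. We must distribute these sets among three pairs of chains, such that the largest members of paired chains are disjoint. This is a dynamic program: process the sets by increasing size and remember the last set of each chain.

If orders are found, solve the linear program for an embedding monotone in them. By (C2), this succeeds for some listed family whenever a tame embedding exists.

## 6. Heights, states and windows

Write $h(u)=u^x+u^y+u^z$. Suppose $f$ is an embedding of $X$ that is not tame. Let $K$ consist of a minimizer and a maximizer of each coordinate. Some point is a hinge of $f(K)$. After reflections and a translation, the hinge is $0$, the minimizers lie in the negative octant, and the maximizers lie in the positive octant.

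A point with two nonnegative coordinates dominates the minimizer of the third coordinate. Dually, a point with two nonpositive coordinates lies below a maximizer. So the pairs that the sign table shows to be coordinatewise comparable form a connected graph on $X$. On such a pair, the difference of $h$ equals the distance. Thus Proposition 4(a) gives polynomially many candidates for $h\circ f$, up to an additive constant.

It remains to solve the following problem. Given a 1-Lipschitz function $h:X\to\mathbb R$, find an embedding with $h(f(p))=h(p)$ for all $p$. **From now on, all embeddings satisfy this condition.**

In every such embedding,
$$\rho(p,q):=\tfrac12\big(d(p,q)+h(p)-h(q)\big)=\sum_i\big(f(p)^i-f(q)^i\big)^+ .$$
Write $p\preceq q$ if $\rho(p,q)=0$. This partial order is the coordinatewise order in every embedding. Let $\operatorname{Inc}(c)$ be the set of points of $X$ incomparable with $c$.

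We may assume that $X$ has least and greatest elements. To arrange this, normalize $h$ to vanish at some point, and add two points of heights $\pm6\operatorname{diam}X$ whose distances are given by height differences. This does not affect solvability.

Let $\wedge$ and $\vee$ denote coordinatewise minimum and maximum, and put
$$m_f(S)=h\big(\textstyle\bigwedge f(S)\big).$$
For $|S|\le2$ this number is determined by $d$ and $h$. Conversely, a map with the correct values on singletons and pairs is an embedding.

An *order type* $\omega$ of $Y\subseteq X$ is a triple $(<_x,<_y,<_z)$ of linear extensions of $\preceq$ on $Y$. Let $P_\omega$ be the polyhedron of embeddings of $Y$ that are weakly increasing in these orders. A *realization* is a pair $(\omega,f)$ with $f\in P_\omega$. Every embedding has a *standard* realization, obtained by breaking ties according to one fixed linear extension.

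If $Y\supseteq\operatorname{Inc}(c)\cup\{c\}$, the *state* of $(\omega,f)$ at $c$ consists of:

- the truth values of $p<_ic$, for $p\in\operatorname{Inc}(c)$ and each axis $i$;
- the numbers $m_f(\{c,p,q\})$, for $p,q\in\operatorname{Inc}(c)$.

**Lemma 7 (splicing).** Let $(\omega,f)$ on $Y$ and $(\omega',g)$ on $Y'$ have the same state at $c$. Then there is a realization of
$$\{p\in Y:p\not\succ c\}\cup\{p\in Y':p\not\prec c\}$$
whose orders follow $\omega$ before $c$ and $\omega'$ after $c$. It retains the states of $f$ at points $\preceq c$ and the states of $g$ at points $\succeq c$.

*Proof.* Shift heights and translate so that $f(c)=g(c)=0$. Define $w=f$ on points $\preceq c$, $w=g$ on points $\succeq c$, and $w=(f\wedge0)+(g\vee0)$ on $\operatorname{Inc}(c)$. Since the sides of $c$ agree, $w$ has the negative parts of $f$ and the positive parts of $g$. It is monotone in the stated orders.

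For $p,q\in\operatorname{Inc}(c)$, possibly equal, the identity $\min(a,b)=\min(a,b,0)+\min(a^+,b^+)$ gives
$$m_w(\{p,q\})=m_f(\{c,p,q\})+m_g(\{p,q\})-m_g(\{c,p,q\})=m_g(\{p,q\}).$$
If $p\prec c$, then meets of $w(p)$ with points not above $c$ are the same as under $f$, and $w(p)$ lies below all points above $c$. The dual statement holds for joins when $p\succ c$. By inclusion–exclusion, heights of joins determine heights of meets. This gives the remaining distances and the claim about states. ∎

Fix a maximal chain $c_0\prec\dots\prec c_r$ in $X$. Define the *windows*
$$Y_j=\{p:p\not\prec c_j,\ p\not\succ c_{j+1}\}=\operatorname{Inc}(c_j)\cup\operatorname{Inc}(c_{j+1})\cup\{c_j,c_{j+1}\}.$$
They cover $X$.

**Lemma 8.** One can compute in polynomial time lists $\mathcal L_j$ of order types of $Y_j$ with the following property. Every standard realization of $X$ has the same states at $c_j$ and $c_{j+1}$ as some realization whose order type is in $\mathcal L_j$.

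*Proof.* The restriction of an embedding to $Y_j\cup\{c_0\}$ is tame, with $K=\{c_0,c_j,c_{j+1}\}$. Indeed, a hinge would lie outside $K$ and above $c_0$, and so would be comparable with both $c_j$ and $c_{j+1}$. Proposition 4 therefore lists its support and its sign table.

Represent each cut by its side containing $c_0$. The sign table prescribes the sets $\{p:p<_ic\}$ and $\{p:p\le_ic\}$ for $c=c_j,c_{j+1}$. For each listed support and table, try to distribute the support among three chains of down-sets, with chain $i$ containing the sets prescribed for axis $i$. The dynamic program of Section 5 does this. Extend the chains to linear extensions, and put their restrictions to $Y_j$ in $\mathcal L_j$.

For the true support and table, (C2) gives an embedding with the same cut measure. It has the same states, because $m(S)-h(c_0)$ is the total weight of the cuts separating $c_0$ from all of $S$. ∎

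By Lemmas 7 and 8, $X$ embeds exactly when there are realizations of the windows, with listed order types, whose states match at each $c_j$. States contain real numbers, so we must understand how they vary.

## 7. Blocks and wires

Fix an order type $\omega$ of $Y$ with $P=P_\omega\ne\emptyset$. Write $p^i$ for $f(p)^i$. *Constant* means independent of $f\in P$.

Write $p\to q$ if $p$ precedes $q$ in at least two orders. If it does so in exactly two, the remaining axis $i$ is the *colour* of the pair. In that case $p^i-q^i=\rho(p,q)>0$ is constant.

Call a triple $T$ *active* if $m(T)$ is not constant. For a nonempty proper subset $U\subset T$, sum over the axes the gaps having $U$ above and $T\setminus U$ below. By inclusion–exclusion, this sum is $\pm m(T)$ plus a number determined by $d$ and $h$. So if $T$ is active, each of the six sets $U$ is a final segment of some order, hence of exactly one. After permuting axes, $T=(A,B,C)$ has the pattern
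$$C<_xA<_xB,\qquad A<_yB<_yC,\qquad B<_zC<_zA. \tag{1}$$
Its *orientation* is the cycle $A\to B\to C\to A$. Its *centre* is $o=(A^x,B^y,C^z)$. We have
$$A-o=(0,-\alpha^-,\alpha^+),\quad B-o=(\beta^+,0,-\beta^-),\quad C-o=(-\gamma^-,\gamma^+,0). \tag{2}$$
The six gaps and $h(o)$ are nonconstant affine functions of $m(T)$. These functions depend only on $d$ and $h$, and not on the orientation.

Put $\bar p=f(p)-\bigwedge f(T)$, and call $p$ *$i$-fixed* if $\bar p^i$ is constant. A pair of colour $i$ transmits this property. Since $h(\bar p)=h(p)-m(T)$, **no point is fixed in all three axes**. The point $A$ is fixed in $y,z$, the point $B$ in $z,x$, and the point $C$ in $x,y$.

Partition $Y$ into the three *sectors*
$$M_A=\{D:D<_yB,\ D>_zC\},\quad M_B=\{D:D<_zC,\ D>_xA\},\quad M_C=\{D:D<_xA,\ D>_yB\},$$
the set $Q^+=\{D:D>_xA,\ D>_yB,\ D>_zC\}$, and the set $Q^-$ defined by the three reverse inequalities. Let $M=M_A\cup M_B\cup M_C$.

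Every $D\in M_A$ satisfies $C<_xD<_xB$. Otherwise $DB$ and $DC$ would both have colour $y$ or both have colour $z$, which would make a gap in (2) constant. So $(D,B,C)$ also has pattern (1). Both $DC$ and $AC$ have colour $y$, so $D^y-A^y$ is constant. Thus $(D,B,C)$ is active, its value of $m$ differs from $m(T)$ by a constant, and it defines the same notion of fixed. If $D-o=(\xi,\eta,\zeta)$, then
$$\rho(B,D)=\beta^+-\xi-\eta,\qquad \rho(C,D)=\gamma^+-\eta. \tag{3}$$
The cyclic analogues hold for $M_B$ and $M_C$.

A *replacement* exchanges a vertex of an active triple for a point of its sector. Replacements are reversible. The triples obtainable from $T$ by replacements form a *block*. Their union $\mathcal K$ splits into three disjoint *tracks* $\mathcal A,\mathcal B,\mathcal C$, according to the role played in (1).

**Lemma 9.** (a) Every active triple that meets $\mathcal K$ belongs to the block.

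(b) $Y\setminus\mathcal K=L\cup R$, where $L\subseteq Q^-$ and $R\subseteq Q^+$ for every triple of the block. In particular, every point of $L$ is $\prec$ every point of $R$.

*Proof.* (a) We may assume that the triple is $A\to V\to W\to A$. Neither $V$ nor $W$ is in $M_A$, because points of $M_A$ have constant difference from $A$.

The point $A$ has arrows to all of $M_B\cup Q^+$ and from all of $M_C\cup Q^-$. So $V\in M_B\cup Q^+$ and $W\in M_C\cup Q^-$. Since $V\to W$, we cannot have both $V\in Q^+$ and $W\in Q^-$.

If $V\in M_B$, replace $B$ by $V$. For the new triple, every point of $Q^-$ has an arrow to $V$. So $W$ lies in the sector of $C$, and a second replacement finishes the proof. The case $W\in M_C$ is symmetric.

(b) A point outside $\mathcal K$ lies in $Q^+$ or $Q^-$ for each triple of the block. A replacement preserves two of the three defining inequalities, so the alternative is the same for all triples. ∎

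Call $z,x,y$ the *top axes* of $\mathcal A,\mathcal B,\mathcal C$ respectively. By (1), a point $D\in\mathcal K$ precedes all of $R$ in the two axes other than its top axis $i$. Hence
$$\rho(D,q)=(D^i-q^i)^+\qquad(q\in R). \tag{4}$$
Let $D_i$ be the last point of $Y\setminus R$ in $<_i$. It lies in the track with top axis $i$, and it is $i$-fixed. Say that the block *continues* if, for each $i$, some point of $R$ precedes $D_i$ in $<_i$.

Suppose it continues. Let $R^i$ be the set of maximizers of $\rho(D_i,\cdot)$ on $R$. By (4), for every $f\in P$ these are the points of $R$ with least $i$-th coordinate. Let $q_i$ be the first point of $R^i$ in a fixed numbering of $X$, and put $T'=\{q_x,q_y,q_z\}$. Then
$$\textstyle\bigwedge f(T')=\bigwedge f(R),\qquad m(T')=h\big(\bigvee f(\mathcal K)\big)-\sum_i\rho(D_i,q_i). \tag{5}$$

**Lemma 10.** The set $T'$ is an active triple, $m(T')-m(T)$ is constant, and the three sets $R^i$ are distinct. If $\mathcal K'$ and $R'$ are the sets associated with the block of $T'$, then $R\cap Q^-(T')=\emptyset$ and $R=\mathcal K'\cup R'$.

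*Proof.* Each $q_i$ is $i$-fixed, so $m(T')-m(T)$ is constant. Hence $T'$ has three points and is active. For some $f$, all its gaps are positive. So $q_i$ is its first point in $<_i$, and $q_i\notin R^j$ for $j\ne i$.

Suppose $p\in R\cap Q^-(T')$. Then $p$ precedes $q_i$ in both axes other than $i$, and $p^i\ge q_i^i$. So $p^i-q_i^i=\rho(p,q_i)$ is constant. This makes $p$ fixed in all three axes, which is impossible. Therefore $R\subseteq\mathcal K'\cup R'$.

By Lemma 9, each triple of the new block avoids $\mathcal K$. Being an antichain, it lies wholly in $L$ or wholly in $R$. Successive triples overlap, so $\mathcal K'\subseteq R$. Finally, a point of $R'$ follows a point of $R$ in each order. So it lies in $Q^+$ for every triple of the old block, and hence in $R$. ∎

Starting from $T_1=T$ and passing to $T'$ as long as possible gives triples $T_1,\dots,T_l$ and blocks $\mathcal K_1,\dots,\mathcal K_l$. We call this sequence the *wire* from $T$. The values of $m$ on all its triples differ by constants. At the end of a wire, the coupling is one-sided.

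**Lemma 11.** Suppose the block of $T$ does not continue. If $f,g\in P$ and $m_g(T)\le m_f(T)$, then some $w\in P$ equals $g$ on $Y\setminus R$ and is a translate of $f$ on $R$.

*Proof.* Say all of $R$ follows $D_x$ in $<_x$. Put $\delta=m_f(T)-m_g(T)\ge0$, $\bar f=f-\bigwedge f(T)$ and $\bar g=g-\bigwedge g(T)$. Let $\bar w=\bar g$ on $Y\setminus R$ and $\bar w=\bar f+(\delta,0,0)$ on $R$. Then $w=\bar w+\bigwedge g(T)$ has the correct heights.

It is monotone in $x$, because $D_x$ is $x$-fixed and $\delta\ge0$. For $i=y,z$, the point $D_i$ and all points of $R$ preceding it are $i$-fixed, by (4). So $\bar w^i=\bar g^i$ up to $D_i$, and $\bar w^i=\bar f^i$ from $D_i$ onwards. Thus $w$ is monotone in these axes too.

Finally, let $p\notin R$ and $q\in R$. In any axis with $q<_ip$, both points come no later than $D_i$, so $w^i=g^i$ at both. Hence $w$ gives the correct value of $\rho(p,q)$. ∎

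**Lemma 12.** Let $c\prec c'$ be points of $Y$ at which states are defined. As $f$ ranges over $P$, the states at each of them form a closed segment, possibly a single point. The relation $\Pi$ between the state at $c$ and the state at $c'$ has one of two types.

- **(W)** The point $c$ lies in a block, and $c'$ lies in the wire from that block. Then $\Pi$ is an affine bijection between nondegenerate segments.
- **(N)** The images $\Pi(s)$ of the states $s$ at $c$ are segments, totally ordered by inclusion.

*Proof.* By Lemma 9(a), all active triples through a given point lie in one block. So the nonconstant entries of its state differ by constants. This gives the segments and the assertion in (W). If either segment is a point, (N) holds.

Otherwise, suppose $c'$ is not in the wire from the block of $c$. Since $c'\succ c$, it is not in the set $L$ of that block. By Lemma 10, $c'$ lies in the set $R$ of the last block of the wire. By Lemma 9, so do all active triples through $c'$. Lemma 11 now says that we can lower the parameter at $c$ to any smaller feasible value without changing the state at $c'$. This is (N). ∎

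## 8. Wires do not branch

We now compare different order types of the same set $Y$. Call $(\omega,f)$ *interior at $T$* if $T$ is active and $m_f(T)$ lies in the interior of its range on $P_\omega$.

In that case, every nonconstant affine function of $m(T)$ that is nonnegative on $P_\omega$ is positive at $f$. So each triple of the wire has positive gaps, and no point of $Y$ lies at its centre. In particular, $Q^+$ and $Q^-$ are exactly the points coordinatewise above and below the centre.

**Lemma 13.** Let $(\omega,f)$ and $(\omega',g)$ be interior at $T$, with $m_f(T)=m_g(T)$. Then they give the same sets $M,Q^+,Q^-$. If they also give $T$ the same orientation, their blocks have the same triples with the same values of $m$, and $f,g$ agree on $\mathcal K$ up to an axis permutation and a translation.

*Proof.* By (2), $D\ge o$ holds exactly when $\rho(A,D)\le\alpha^+$, $\rho(B,D)\le\beta^+$ and $\rho(C,D)\le\gamma^+$. This determines $Q^+$. The set $Q^-$ is determined dually.

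Suppose the orientations agree. Permute axes and translate so that $f=g$ on $T$ and $o=0$. By (3), a point of $M$ is determined by its sector, its height and its distances to $T$. So it suffices to show that the sectors agree.

If they do not, then by symmetry some $D$ lies in $M_A$ for $f$ and in $M_B$ for $g$. Write $f(D)=(\xi,\eta,\zeta)$ and $g(D)=(\xi',\eta',\zeta')$, so that $\zeta'<0<\zeta$. Computing $\rho(C,D)$ by (3) and by its cyclic analogue gives $\eta=\eta'+\zeta'$. Equality of heights then gives $\xi'=\xi+\zeta$. So $\xi'>\xi$ and $\eta'>\eta$.

The function $\phi(s)=\|s-g(D)\|_1-\|s-f(D)\|_1$ is therefore nonincreasing in $s^x$ and $s^y$. It is nondecreasing in $s^z$, and strictly increasing near $s^z=0$. By (2), $\phi(A)>\phi(B)$. But both values are zero, a contradiction.

So $f=g$ on $M$, with the same sectors. Repeat the argument along replacements. ∎

**Lemma 14.** Fix a triple $T_1\subseteq Y$, an orientation of it, and a number $t$. Consider all realizations of $Y$ that are interior at $T_1$, have this orientation, and have $m(T_1)=t$. For any triple $T^*$, the realizations in which $T^*$ belongs to the wire from $T_1$ give at most $2|Y|$ values of $m(T^*)$.

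*Proof.* We claim that any two of these realizations $f,g$ whose wires have at least $j$ blocks have the same $T_j$ and the same $m(T_j)$. Given the claim, Lemma 13 shows that $m(T^*)$ is determined by the index $j$ of its block and the orientation of $T_j$. This proves the lemma.

Assume the claim for $j$, and suppose both wires continue beyond block $j$. Write $T=T_j$, and let $\mathcal K$ and $R$ refer to its block.

*Step 1: $\mathcal K$ and $R$ are the same for $f$ and $g$.* Since $R=Q^+\setminus\mathcal K$, it suffices to treat $\mathcal K$. If the orientations of $T$ agree, apply Lemma 13.

Suppose they differ, so $j\ge2$. By (5) and Lemma 10, in both realizations $\mathcal K$ avoids $Q^-$ and lies coordinatewise above $\bigwedge T$. We show that $\mathcal K=M$ in both.

Suppose this fails for $f$. Then some replacement produces a triple with one point $q\in Q^+$ and two points in $M$. Let $D$ be the point of this triple with $q\to D$. By cyclic symmetry, assume $D\in M_A$. Then $q\in\mathcal C$, with $q<_xD$ and $q<_zD$.

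The point $q$ follows $A$ in $x$ and $y$. It also follows $A$ in $z$, since otherwise the pair $Aq$ would have colour $z$ and $q$ would be fixed in all axes. Thus
$$A^x\le q^x<D^x,\qquad A^z\le D^z,\qquad A^y\le D^y,$$
where the last inequality holds because $D\ge\bigwedge T$. So $A\prec D$, and (3) gives
$$(\rho(C,D)-\gamma^+)-(\rho(B,D)-\beta^+)=D^x-A^x>0.$$

For $g$, permute axes so that $(A,C,B)$ has pattern (1). Since $D\in M$ and $D\succ A$, the point $D$ again lies in the sector of $A$. Now (3), with $B$ and $C$ exchanged, shows that the same expression equals $g(A)^x-g(D)^x\le0$. This is a contradiction.

*Step 2: $T_{j+1}$ is the same.* Consider the functions $\rho(D,\cdot)$ on $R$, for $D\in\mathcal K$, that are not identically zero. By (4), their sets of maximizers are exactly the three distinct sets $R^i$. So these sets, and hence $T_{j+1}$, are determined by $\mathcal K$ and $R$.

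For each of the three sets, choose among the points $D$ with that maximizer set one whose maximum is largest. Call the chosen points $E_1,E_2,E_3$. In both realizations they lie in different tracks, and each attains the maximum over $\mathcal K$ in its top axis. The three largest maxima are the terms subtracted in (5).

*Step 3: $m(T_{j+1})$ is the same.* By (5), it remains to compare $h(\bigvee\mathcal K)$. If the orientations agree, use Lemma 13.

Otherwise $\mathcal K=M$ lies above $\bigwedge T$. A point of $M$ can then leave the bounding box of $T$ only in its top axis. Writing $\varepsilon(D)$ for the distance from $D$ to that box, we get
$$h\big(\textstyle\bigvee\mathcal K\big)=h(o)+\alpha^++\beta^++\gamma^++\varepsilon(E_1)+\varepsilon(E_2)+\varepsilon(E_3).$$
For $D\in M_A$, the nearest point of that box lies in the box spanned by $A,B$ if $D^x\ge A^x$, and in the box spanned by $A,C$ otherwise. Hence, for every $D\in M$,
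$$\varepsilon(D)=\min_{V\ne W\in T}\tfrac12\big(d(D,V)+d(D,W)-d(V,W)\big).$$
This is the same for $f$ and $g$, which completes the induction. ∎

## 9. The algorithm

Discard the order types with $P_\omega=\emptyset$. For $\omega\in\mathcal L_j$, let $\operatorname{In}(\omega)$ and $\operatorname{Out}(\omega)$ be its segments of states at $c_j$ and $c_{j+1}$, and let $\Pi_\omega$ be the relation between them. Put $\operatorname{Reach}(\omega)=\operatorname{Out}(\omega)$ for $j=0$. For $j>0$, put
$$\operatorname{Reach}(\omega)=\Pi_\omega\Big(\operatorname{In}(\omega)\cap\bigcup_{\omega'\in\mathcal L_{j-1}}\operatorname{Reach}(\omega')\Big).$$
By Lemmas 7 and 8, an embedding exists if and only if $\operatorname{Reach}(\omega)\ne\emptyset$ for some $\omega\in\mathcal L_{r-1}$.

Each such set is a finite union of closed subsegments of $\operatorname{Out}(\omega)$. We compute it segment by segment using linear programming, merge overlaps, and store its connected components.

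**Lemma 15.** The total number of components is polynomial in $n$.

*Proof.* If $\omega$ has type (N), then $\operatorname{Reach}(\omega)$ is empty or a single segment. This includes every $\omega\in\mathcal L_0$. Call a state a *seed* if it is an endpoint of such a segment, or an endpoint of some $\operatorname{Out}(\omega')\cap\operatorname{In}(\omega)$ for consecutive windows. There are polynomially many seeds.

*Tracing back to a seed.* Let $s_j$ be an endpoint of a component of $\operatorname{Reach}(\omega_{j-1})$, where $\omega_{j-1}\in\mathcal L_{j-1}$ has type (W). Its preimage $s_{j-1}$ lies in some $\operatorname{Reach}(\omega_{j-2})$. If $s_{j-1}$ is not a seed, it is interior to $\operatorname{Out}(\omega_{j-2})\cap\operatorname{In}(\omega_{j-1})$. It must then be an endpoint of a component of $\operatorname{Reach}(\omega_{j-2})$, and $\omega_{j-2}$ must have type (W).

Continuing backwards gives a seed $s_i$, states $s_i,\dots,s_j$, and order types $\omega_i,\dots,\omega_{j-1}$ of type (W) that map each state to the next. Every intermediate state is interior to the corresponding intersection of segments.

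If $j=i+1$, then $s_i$ and $\omega_i$ determine $s_j$. Assume $j>i+1$. For small $|\tau|$ there are then nonconstant affine families of states $s_l(\tau)$, with $s_l(0)=s_l$, and embeddings $f_l^\tau\in P_{\omega_l}$ with states $s_l(\tau)$ and $s_{l+1}(\tau)$. Splicing them gives one order type $\Omega$ of $Y=Y_i\cup\dots\cup Y_{j-1}$, and embeddings $w^\tau\in P_\Omega$ with all the states $s_l(\tau)$.

*For each pair $c_l,c_{l+1}$ with $i\le l<j$, the order type $\Omega$ has type (W).* Otherwise the images are nested. Then for some $\tau\ne\tau'$, an embedding in $P_\Omega$ has the states $s_l(\tau)$ and $s_{l+1}(\tau')$. Splice it with $f_l^\tau$ below $c_l$ and with $f_l^{\tau'}$ above $c_{l+1}$. The result lies in $P_{\omega_l}$ and has these two states. This is impossible, because $\Pi_{\omega_l}$ is a bijection.

*Counting.* It follows that, in $\Omega$, the point $c_j$ lies in the wire from the block of $c_i$. Choose triples $T_1\ni c_i$ and $T^*\ni c_j$ whose values of $m$ vary with $\tau$. The realization $(\Omega,w^0)$ is interior at $T_1$, and $m(T_1)$ is recorded in $s_i$.

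Fix $i$, $j$, $s_i$, $T_1$, its orientation, $T^*$ and $\omega_{j-1}$. There are polynomially many such choices. By Lemma 14, each leaves at most $2|Y|$ values of $m(T^*)$. That value determines $s_j$ on the segment $\operatorname{Out}(\omega_{j-1})$. So there are polynomially many endpoints. ∎

Every stored endpoint is an endpoint of the set of states reachable through one particular sequence of order types. That set is the projection of a linear program of polynomial size. So all stored numbers have polynomial bit length, and the computation runs in polynomial time.

To recover an embedding, choose order types backwards. At each step, pick one whose reachable set meets the segment of input states compatible with the order types already chosen. Solve the linear program for the resulting sequence, and splice.

Finally, run the procedure for tame embeddings from Section 5, and run the present procedure for each candidate height function from Section 6. Any output is an embedding, and one of these runs succeeds whenever an embedding exists. This proves Theorem 1. ∎

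## References

1. D. Avis and M. Deza, The cut cone, $L^1$ embeddability, complexity, and multicommodity flows, *Networks* 21 (1991), 595–617.
2. H.-J. Bandelt and V. Chepoi, Embedding metric spaces in the rectilinear plane: a six-point criterion, *Discrete Comput. Geom.* 15 (1996), 107–117.
3. H.-J. Bandelt, V. Chepoi and M. Laurent, Embedding into rectilinear spaces, *Discrete Comput. Geom.* 19 (1998), 595–604.
4. H.-J. Bandelt and A. Dress, A canonical decomposition theory for metrics on a finite set, *Adv. Math.* 92 (1992), 47–105.
5. M. Bentert, F. V. Fomin, P. A. Golovach and M. S. Ramanujan, How to make shortest-path metrics Euclidean by reweighting a few edges, arXiv:2611.37591 (2026).
6. N. Catusse, V. Chepoi and Y. Vaxès, Embedding into the rectilinear plane in optimal $O(n^2)$ time, *Theoret. Comput. Sci.* (2011); arXiv:0910.1059.
7. M. Deza and M. Laurent, *Geometry of Cuts and Metrics*, Springer, 1997.
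8. J. Edmonds, Embedding into $l_\infty^2$ is easy, embedding into $l_\infty^3$ is NP-complete, *Discrete Comput. Geom.* 39 (2008), 747–765.
9. D. Eppstein, Optimally fast incremental Manhattan plane embedding and planar tight span construction, arXiv:0909.1866 (2009).
10. R. Impagliazzo, R. Paturi and F. Zane, Which problems have strongly exponential complexity?, *J. Comput. System Sci.* 63 (2001), 512–530.
11. S. M. Malitz and J. I. Malitz, A bounded compactness theorem for $L^1$-embeddability of metric spaces in the plane, *Discrete Comput. Geom.* 8 (1992), 373–385.
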